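\documentclass[a4paper,11pt]{article}

\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{fullpage,times}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\ALG}{\mathrm{ALG}}
\newcommand{\Call}{\mathrm{Call}}
\newcommand{\Shave}{\mathrm{Shave}}
\newcommand{\Leb}{\mathrm{Leb}}
\newcommand{\dist}{\mathrm{dist}}

\title{The $(h,k)$-Server Problem on the Line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the $(h,k)$-server problem, an online algorithm with $k$ servers is compared to an offline optimum with $h\le k$ servers. On uniform metrics and on trees of bounded depth, taking $k=2h$ makes the competitive ratio constant. Whether any number of extra servers achieves this on the line has been open: the best published lower bound there is $3.146$, and for general metrics it is $\Omega(\log\log h)$.

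We show that every randomized algorithm on the line has competitive ratio $\Omega(\log h)$, however large $k$ is. In particular, the infinite server problem on the line has no competitive algorithm. We also give a deterministic algorithm that is $O(\log n)$-competitive on $n$ equally spaced points whenever $k-h=\Omega(n)$. Consequently, if $h$, $k-h$ and $n-k$ are all proportional to $n$, the competitive ratio on this metric is $\Theta(\log h)$, both with and without randomization.
\end{abstract}

\section{Introduction}

The $k$-server problem of Manasse, McGeoch and Sleator~\cite{MMS90} asks us to serve a sequence of requests in a metric space with $k$ mobile servers. Each request is a point, which some server must visit before the next request is revealed. The cost is the total distance traveled.

We consider the version with resource augmentation, called the $(h,k)$-server problem or the weak adversary model~\cite{Kou99}. Here the offline optimum has only $h\le k$ servers. The basic question is how far spare servers can make up for not knowing the future. We study it on the line, the simplest metric in which a server's movement matters at many distance scales at once.

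\subsection{Previous work}

For $h=k$, the deterministic ratio is at least $k$~\cite{MMS90} and at most $2k-1$~\cite{KP95}, and a recent preprint shows that it equals $k$~\cite{CKZ26}. The randomized ratio is $\Omega(\log^2k)$ on some metrics~\cite{BCR23}. Another recent preprint gives a matching upper bound on all metrics~\cite{OAI26}.

\medskip\noindent{\bf The $(h,k)$-server problem.}
On uniform metrics~\cite{ST85} and weighted stars~\cite{Young94}, the deterministic ratio is $k/(k-h+1)$. Bansal, Eli\'a\v{s}, Je\.z and Koumoutsos~\cite{BEJK19} proved that it is constant on trees of constant depth when $k=(1+\epsilon)h$. Randomized algorithms achieve $O(D\log(1/\epsilon))$ on hierarchically separated trees of depth $D$~\cite{BCLLM18,BGMN19}. Bienkowski, Byrka, Coester and Je\.z~\cite{BBCJ20} showed that the dependence on depth cannot be removed. They proved a lower bound of $\Omega(\log\log h)$ for all $k$, on trees of large depth and large degree.

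\medskip\noindent{\bf The line.}
Double Coverage and the Work Function Algorithm both have ratio $\Omega(h)$ on the line with $k=2h$~\cite{BEJKP18,BEJK19}. Bansal et al.~\cite{BEJK19} asked for an $o(h)$-competitive algorithm for this metric, and for a nontrivial lower bound. Coester, Koutsoupias and Lazos~\cite{CKL21} proved a lower bound of $3.146$. They also studied the \emph{infinite server problem}, in which an unlimited supply of servers starts at one point. They showed that it has a competitive algorithm on the line if and only if the $(h,k)$-server problem on the line has constant ratio as $k/h\to\infty$, and left open whether this is the case.

\subsection{Our Results}

Our main result answers this question in the negative.

\begin{theorem}\label{thm:lb}
On the line, every randomized algorithm for the $(h,k)$-server problem has competitive ratio $\Omega(\log h)$. The implied constant does not depend on $k$.
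\end{theorem}

\begin{corollary}\label{cor:inf}
No algorithm, deterministic or randomized, is competitive for the infinite server problem on the line.
\end{corollary}

Theorem~\ref{thm:lb} is also an exponential improvement on the bound of~\cite{BBCJ20} for general metrics. Like~\cite{BBCJ20}, we use a recursion in which every level increases the number of servers that the online algorithm would need. Like Bubeck, Coester and Rabani~\cite{BCR23}, we let the adversary profit from the random imbalance between different regions. The main new step is to synchronize the adversary's movements at all scales so that most of them cancel.

Next we give an algorithm for the usual discretization of the line.

\begin{theorem}\label{thm:ub}
On $n$ equally spaced points, for $h<k\le n$, there is a deterministic algorithm with competitive ratio $O\big((\frac{n}{k-h})^{5/2}\log n\big)$.
\end{theorem}

The algorithm is primal-dual in the sense of Young~\cite{Young94}. It maintains a height function that certifies a lower bound on the optimum, and it places servers according to the square root of the Laplacian of this function. The two bounds meet when a constant fraction of the points is occupied.

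\begin{theorem}\label{thm:tight}
Fix $\epsilon>0$. On $n$ equally spaced points, if $h\ge\epsilon n$ and $h+\epsilon n\le k\le(1-\epsilon)n$, then the deterministic and the randomized competitive ratios are both $\Theta(\log n)=\Theta(\log h)$.
\end{theorem}

We do not prove a matching upper bound for the unrestricted line. There, the randomized ratio lies between $\Omega(\log h)$ and the $O(\log^2h)$ that~\cite{OAI26} gives by ignoring the extra servers. None of our proofs uses~\cite{OAI26}.

\subsection{Notation and Preliminaries}

An algorithm is $R$-competitive if $\E[\ALG_k(\sigma)]\le R\cdot\OPT_h(\sigma)+b$ for all request sequences $\sigma$, with $b$ independent of $\sigma$. For a lower bound it suffices to give a distribution of sequences that is hard for all deterministic algorithms. Any solution can be made lazy at no extra cost, so we may let servers stop at points outside the given metric. For a function $f$ and a configuration $X$, we write $f(X)=\sum_{z\in X}f(z)$.

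A \emph{fractional solution} of mass $\mu$ is a sequence of nonnegative measures of total mass $\mu$ that has mass at least $1$ at each request when it arrives. It pays the transportation cost between consecutive measures. If the net mass crossing each point $z$ from left to right is $F(z)$, this cost is $\int|F(z)|\,dz$. We use the standard rounding by quantiles (cf.~\cite{Tur05}).

\begin{lemma}\label{lem:round}
Consider a fractional solution of mass $\mu$ on the line.
\begin{enumerate}[(i)]
\item If $\mu\le h$, some solution with $h$ servers costs no more, apart from the initial placement.
\item If $k/2\le\mu<k$, it can be converted online into a deterministic solution with $k$ servers that costs at most $k/(k-\mu)$ times as much, apart from the initial placement.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $y:(0,\mu]\to\R$ be the quantile function of the current measure. A move costs $\int|y-y'|$, and $y$ equals the request on an interval of length $1$.

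For (i), add stationary mass so that $\mu=h$. Place server $j$ at $y(j-U)$, where $U$ is uniform in $[0,1)$ and chosen once. The expected cost equals the fractional cost.

For (ii), let $\omega=1-\mu/k\le1/2$. Consider the windows $(j(1-\omega),\,j(1-\omega)+\omega]$, $j\ge1$, that lie in $(0,\mu]$. They are disjoint, there are at most $k$ of them, and every interval of length $1$ in $(0,\mu]$ contains one. Place server $j$ at the average of $y$ over window $j$. This multiplies the cost by at most $1/\omega$.
\end{proof}

\subsection{Organization}

Section~\ref{sec:lb} contains the lower bounds, except for some moment estimates, which are in Appendix~\ref{sec:app}. Section~\ref{sec:alg} describes and analyzes the algorithm, and can be read independently.

\section{Lower Bound on the Line}\label{sec:lb}

We begin with the idea. The requests sweep over an interval many times, and the number of sweeps over a region fluctuates randomly at every scale. An online algorithm cannot exploit these fluctuations, and it pays a constant per request. The adversary knows which regions will be swept more often, and shifts a few servers there.

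Suppose that at some scale the adversary plans $N$ fluctuations ahead. It can then raise the density of servers seen by a typical request by a factor $1+\Omega(1/N)$, using a flow of about $N^{-3/2}$ per request. Thus $N$ scales give a constant factor. Paid for separately, their flows would cost $N^{-1/2}$ per request. But on the line these flows cross the same points, with unrelated signs. If they are carried out at the same time, their sum is only about $\sqrt N\cdot N^{-3/2}=1/N$. To arrange this, the adversary sends mass across a region only while that region is being requested.

\subsection{The request sequence}

Let $m$ be a sufficiently large integer, and set
\[
M=2^m,\qquad d=M^{100},\qquad B=3M^{400},\qquad L=(d+1)m .
\]
The exponents are not optimized. All implied constants in this section are absolute.

For $i=0,\dots,d$, a \emph{level-$i$ cell} is an interval $I$ of length $W_i$. We define a random request sequence $\Call(I)$. We write $D_i=W_i/B$ and refer to $W_iD_i$ as the \emph{volume} of the call.

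\medskip\noindent{\bf Level $0$.}
Let $W_0=B^2$. The call consists of $2B$ passes. Each pass requests the midpoints of the $B^2$ unit intervals of $I$, from left to right.

\medskip\noindent{\bf Level $i\ge1$.}
Write $W'=W_{i-1}$, $D'=D_{i-1}$, $w=BW'$ and $p=1-1/M$. We measure positions from the left end of $I$. Let $G_0$ be the function of period $Mw$ that is linear between multiples of $w$ and satisfies
\[
G_0(xw)=-w\,x(M-x)/M\qquad(x=0,\dots,M).
\]
For $x\in\Z_M$, let $G_x(z)=G_0(z-xw)$. These functions are $1$-Lipschitz, take values in $[-Mw/4,0]$, and have mean $\bar G=-w(M^2-1)/(6M)$. Set
\[
\lambda=(2M-1)w+\bar G\in[Mw,2Mw],\qquad D_i=B\lambda,\qquad W_i=B^2\lambda .
\]
Then $I$ consists of a whole number of periods. We partition it into level-$(i-1)$ cells, its \emph{children}. The values of $G_x$ at their midpoints are multiples of $D'$, and so are $pw$ and $Mw$.

The procedure $\Shave(x,H_*)$ performs one \emph{sweep} for each $H=0,-D',-2D',\dots,H_*+D'$. The sweep calls, from left to right, every child whose midpoint $z$ has $G_x(z)\ge H$. So this child is called $(G_x(z)-H_*)_+/D'$ times in total. All calls use fresh randomness.

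Finally, $\Call(I)$ consists of $B$ independent \emph{rounds}. A round is as follows.
\begin{enumerate}
\item Choose $x_0\in\Z_M$ uniformly at random.
\item For $j=0,\dots,M^2-1$: run $\Shave(x_j,-pw)$. Then let $x_{j+1}=x_j$ with probability $1/M$, and $x_{j+1}=x_j\pm1$ with probability $p/2$ each.
\item Run $\Shave(x_{M^2},-Mw)$.
\end{enumerate}

The function $G_0$ is, up to scaling and a shift, the Green function of the cycle. We use it through the following identities.

\begin{observation}\label{obs:green}
$\E\,G_{x_0}=\bar G$, and $\E[G_{x_{j+1}}\mid x_j]=\min(G_{x_j},-pw)+pw/M$.
\end{observation}
\noindent
It suffices to check these at multiples of $w$. There the second difference of $G_0$ is $2w/M$, except at the peak, where it is $2w/M-2w$. The values next to the peak are $-pw$.

By Observation~\ref{obs:green}, the number of calls that a round makes to the child with midpoint $z$, multiplied by $D'$, equals
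\begin{equation}\label{eq:profile}
\lambda+\big(G_{x_0}(z)-\bar G\big)+\sum_{j<M^2}\big(G_{x_{j+1}}(z)-\E[G_{x_{j+1}}(z)\mid x_j]\big).
\end{equation}
Its average over the children in one period is always $\lambda$. Hence the volumes of the child calls add up to exactly $W_iD_i$. Note also that $\log W_d=\Theta(L)$.

\subsection{Proof of Theorem~\ref{thm:lb}}

We state one lemma for the online cost and one for the offline cost, and deduce the lower bounds from them.

We say that a random request sequence \emph{turns $f$ into $g$ at price $V$} if every deterministic online algorithm, starting in any configuration $X$ and ending in $X'$, satisfies
\[
\E[\text{cost}]\ \ge\ V+\E[g(X')]-f(X).
\]
Prices add when sequences are concatenated. For a level-$i$ cell $I$, define the trapezoid
$\phi_I(z)=\min(D_i,\dist(z,\R\setminus I))$.

\begin{lemma}[Online cost]\label{lem:on}
Let $I$ be a level-$i$ cell, and let $f$ be $1$-Lipschitz and constant on $I$. Then $\Call(I)$ turns $f+\phi_I$ into $f$ at price $\big(1-2M(i+1)/B\big)W_iD_i$.
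\end{lemma}

\begin{lemma}[Offline cost]\label{lem:off}
For a level-$d$ cell $I$ there is a measure on $I$ of mass at most $2W_d/L$ such that $\Call(I)$ has a fractional solution that starts and ends in this measure and has expected cost $O(W_dD_d/L)$.
\end{lemma}

In the next two proofs we write $W=W_d$ and $D=D_d$. The price in Lemma~\ref{lem:on} is then $(1-o(1))WD$.

\begin{proof}[Proof of Theorem~\ref{thm:lb} and Corollary~\ref{cor:inf}]
Take the largest $m$ for which $W\le h$. Increasing $m$ by one changes $L$ by a bounded factor, so $L=\Theta(\log h)$. For $j=1,\dots,\ell$, let $I_j$ be the middle third of $\hat I_j=[3(j-1)W,3jW]$. The sequence makes $B$ calls to $I_1$, then $B$ calls to $I_2$, and so on.

Let $\delta_j(z)=\dist(z,\R\setminus\hat I_j)$ and $f=\sum_j\min(W,\delta_j)$. For $H=W,W-D,\dots,D$ we have $\min(H,\delta_j)\ge\min(H-D,\delta_j)+\phi_{I_j}$. By Lemma~\ref{lem:on}, each call to $I_j$ therefore lowers $H$ by $D$ at price at least $WD/2$. As $BD=W$, the whole sequence turns $f$ into $0$ at price $\ell W^2/2$. Since $f\le W$, every online algorithm pays at least $\ell W^2/2-kW$ in expectation.

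The adversary uses Lemma~\ref{lem:off} and shifts its measure by $3W$ between cells. By Lemma~\ref{lem:round}(i), $\E[\OPT_h]=O(\ell W^2/L)$, plus a term independent of $\ell$. Letting $\ell\to\infty$ proves the theorem.

For the corollary, let all servers start at $0$. Since $f(0)=0$, the online cost is at least $\ell W^2/2$, however many servers are used. The optimum is at most $\OPT_h$, and $h$ is arbitrary.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:tight}]
Let the points be $\frac12,\frac32,\dots,n-\frac12$. Take the largest $m$ for which $W\le\sqrt n$, so that $L=\Theta(\log n)$. Place $\lfloor n/W\rfloor$ level-$d$ cells side by side in $[0,n]$, starting at $0$. Call each of them once, and repeat this $\ell$ times.

By Lemma~\ref{lem:on}, each repetition turns a constant function $H$ into $H-D$ at price $(1-o(1))nD$. So the online cost is at least $\ell D\big((1-o(1))n-k\big)\ge\ell D\epsilon n/2$. The adversary needs mass at most $2n/L\le h$ and pays $O(\ell Dn/L)$.
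\end{proof}

\subsection{The online cost}

\begin{proof}[Proof of Lemma~\ref{lem:on}]
We use three rules, in which $g$ is $1$-Lipschitz.
\begin{enumerate}[(a)]
\item If $g'\le g$, then any sequence, including the empty one, turns $g$ into $g'$ at price $0$.
\item If $g'\le g$, then a request at $r$ turns $g$ into $g'$ at price $g(r)-g'(r)$.
\item If $g'$ depends on a fresh random choice and $\E g'\le g$, then making this choice turns $g$ into $g'$ at price $0$.
\end{enumerate}
The first two hold because moving from $X$ to $X'$ costs at least $g(X')-g(X)$. The third holds because the current configuration does not depend on the choice. Let $\delta(z)=\dist(z,\R\setminus I)$. We proceed by induction on $i$.

For $i=0$, a pass turns $f+\min(\delta,H)$ into $f+\min(\delta,H-\frac12)$, for $H=B,B-\frac12,\dots,\frac12$. Indeed, on each of the at least $W_0-2B$ unit intervals where $\delta\ge H$, we first leave a spike of height $\frac12$ at the midpoint, using (a). We remove the spike when the midpoint is requested, using (b). The total price is $B(W_0-2B)=(1-2/B)W_0D_0$.

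Let $i\ge1$. Our functions will have the form $f+\min(\delta,g)$ with $g\ge0$, and we call $g$ the \emph{profile}. We show that a round turns a constant profile $H_0\ge\lambda$ into $H_0-\lambda$. The $B$ rounds then take $H_0$ from $D_i$ to $0$.

Let $a_j=H_0-\bar G-jpw/M$. The profile before the $j$th shave will be $a_j+G_{x_j}$. A shave to level $H_*$ will turn it into $a_j+\min(G_{x_j},H_*)$. By Observation~\ref{obs:green}, each random choice of an $x_j$ preserves the expected profile. Since $\min(\delta,\cdot)$ is concave, rule (c) applies. The last shave ends at the constant $a_{M^2}-Mw=H_0-\lambda$.

It remains to treat one sweep. It must turn the profile $\min(g,H)$ into $\min(g,H-D')$, where $g=a_j+G_{x_j}$ and $H$ is the level of the sweep plus $a_j$. Say that a child $c$ is \emph{flat} if $\min(\delta,g)\ge H$ on all of $c$. Flat children are called in this sweep, and
\[
f+\min(\delta,g,H)\ \ge\ f+\min(\delta,g,H-D')+\sum_{c\text{ flat}}\phi_c .
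\]
The right side is $1$-Lipschitz. On each flat child $c$ it equals a constant plus $\phi_c$. We pass to it by (a), and remove the terms $\phi_c$ one at a time by induction. For the other calls we use (a).

We now count the calls to flat children. Always $H\le2D_i$. Discard the periods that come within $2D_i$ of an end of $I$, which are at most a $6/B$ fraction of all periods. Since $g$ is $1$-Lipschitz, a remaining child is called without being flat at most $W'/(2D')$ times per shave. This is at most $M^2W'/D'$ times per round, against an average of $\lambda/D'\ge MBW'/D'$ calls. So flat calls have at least a $1-(M+6)/B\ge1-2M/B$ fraction of the volume, which completes the induction.
\end{proof}

\subsection{The offline cost}

For a level-$i$ cell $I$, the \emph{reserve} $\rho_I$ consists of mass $D_i$ at each end of $I$, together with the reserves of all its children. Its total mass is $2(i+1)W_i/B$.

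Let $u>0$ and $|J|\le1$. A \emph{$(u,J)$-plan} for $\Call(I)$ is a fractional solution inside $I$ with the following two properties. It starts in the measure $u\cdot\Leb_I+\rho_I$, where $\Leb_I$ is the length measure on $I$. It ends in the same measure, except that mass $JD_i$ has moved from the left end of $I$ to the right end. Thus $u$ is the density of servers available to the call, and $J$ is a flow that the call carries on behalf of higher levels. Let $C_i(u,J)$ be the expected optimal cost of a plan, divided by the volume $W_iD_i$.

\begin{observation}\label{obs:easy}
We have $C_i(u,J)\le|J|+C_i(u,0)$ and $C_i(u,0)\le4$. If $u\ge1$, then $C_i(u,0)\le1/B$.
\end{observation}
\noindent
For the first bound, move the mass $JD_i$ after the call. For the others, $C_i(u,0)\le C_0(u,0)$ because we may use $(u,0)$-plans for all children. At level $0$, one unit of the reserve can follow the requests, at cost at most $2W_0$ per pass. If $u\ge1$, we instead gather a unit of mass at each midpoint and spread it out again at the end.

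The next lemma is the heart of the construction. It says that one level increases the density on average, while it changes the flow by a small amount whose mean is negligible.

\begin{lemma}[One level]\label{lem:level}
There are absolute constants $c_0,c_1>0$ with the following property. Let $1\le i\le d$, $0<u\le1$ and $0<\epsilon\le\frac1{10}$. Let $N\in[M^{20},M^{101}]$ be a power of two, let $\alpha=m/N$, and suppose $|J|\le\epsilon u/N$. Then there are random variables $\xi$ and $Y$, with $|\xi|\le\epsilon$ and $|J+Y|\le1$, such that
\[
C_i(u,J)\le\E\,C_{i-1}\big(u(1+\xi),\,J+Y\big)+5M/B,
\]
\[
\E\xi\ge c_0\epsilon\alpha,\qquad \E\xi^2\le c_1\epsilon^2\alpha,\qquad
|\E Y|\le\alpha\,\frac{\epsilon u}{N},\qquad \E Y^2\le c_1\alpha\Big(\frac{\epsilon u}{N}\Big)^2 .
\]
\end{lemma}

We prove it in Section~\ref{sec:level}. First we iterate it, choosing $N$ according to the density reached so far and the number of levels that remain.

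\begin{proof}[Proof of Lemma~\ref{lem:off}]
The measure is $\Leb_I/L+\rho_I$, so we must show that $C_d(1/L,0)=O(1/L)$. Fix $\epsilon=\min(\frac1{10},\frac{c_0}{4c_1})$, $\beta=\min(1,c_0\epsilon/4)$ and $\eta=\beta/12$. Let $K$ be a large constant. For a level $i$ and a density $u\in(0,2]$, put
\[
s=(i+1)m,\qquad R=\eta s\sqrt u,\qquad J_*=\frac{\epsilon u}{R}=\frac{\epsilon\sqrt u}{\eta s},
\]
\[
\Psi_i(u,J)=\frac{K(3-\sqrt u)}{s}+\frac{J^2}{J_*}+4\Big(\frac{2M^{20}}{R}\Big)^4 .
\]
We claim that $C_i(u,J)\le\Psi_i(u,J)+5(i+1)M/B$. This suffices, because $L\ge M^{100}$ gives
\[
\Psi_d(1/L,0)\le3K/L+O(M^{80}/L^2)=O(1/L).
\]

We prove the claim by induction on $i$. Note that $|J|\le J^2/J_*+J_*$, and that $J_*\le K/s$ if $K$ is large. So Observation~\ref{obs:easy} gives the claim if $u\ge1$ or $R\le2M^{20}$. This includes the case $i=0$. If $|J|>J_*$, then $C_i(u,J)\le J^2/J_*+C_i(u,0)$, so the claim for $J$ follows from the claim for $0$.

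We may thus assume that $u<1$, $R>2M^{20}$ and $|J|\le J_*$. Apply Lemma~\ref{lem:level} with the power of two $N\in(R/2,R]$. It remains to show that $\E\,\Psi_{i-1}(u(1+\xi),J+Y)\le\Psi_i(u,J)$. By our choice of $\epsilon$ we have $\E\xi^2\le\E\xi/4$. Expanding to second order gives
\[
\E(1+\xi)^{1/2}\ge1+\beta\alpha,\qquad \E(1+\xi)^{-2}\le1-\beta\alpha,\qquad \E(1+\xi)^{-1/2}\le1 .
\]
Also, $s$ drops to $s-m$, and $s/(s-m)\le1+2m/s\le1+2\eta\alpha\sqrt u$. We bound the three terms of $\Psi$ in turn.
\begin{enumerate}
\item The first term changes in expectation by at most
$\frac{K\alpha\sqrt u}{s}(6\eta-\beta)=-\frac{\beta K}{2}\cdot\frac{\alpha\sqrt u}{s}$.
\item The new value of $J_*$ is at least $J_*\sqrt{1+\xi}$. Using $\epsilon u/N\le2J_*$ and Cauchy--Schwarz,
\[
\E\frac{(J+Y)^2}{\sqrt{1+\xi}}\le J^2+2|J|\big(|\E Y|+\E|\xi Y|\big)+2\,\E Y^2\le J^2+O(\alpha J_*^2).
\]
So the second term grows by $O(\alpha J_*)=O(\alpha\sqrt u/s)$, with a constant that does not depend on $K$.
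\item The third term is multiplied in expectation by at most $(1+2\eta\alpha)^4(1-\beta\alpha)\le1$.
\end{enumerate}
For large $K$, the total change is negative.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:level}}\label{sec:level}

Let $\gamma=\epsilon u$, so that $|J|\le\gamma/N$. Our plan will be periodic, so we index the children by $c\in\Z_\nu$, where $\nu=MB$. For a function $f$ on $\Z_\nu$, let $\|f\|^2$ be the average of $f^2$. For $-\nu/2<q\le\nu/2$, let $\hat f(q)$ be the average of $f(c)e^{-2\pi\mathrm{i}qc/\nu}$. We use the derivatives
\[
\nabla f(c)=\frac{\lambda}{W'}\big(f(c+1)-f(c)\big),\qquad \partial f(c)=\tfrac12\big(\nabla f(c)+\nabla f(c-1)\big).
\]
Since $\lambda/W'\in[\nu,2\nu]$, both multiply $\hat f(q)$ by a number of modulus $O(|q|)$. For $\partial$ and $|q|\le M$, the modulus is $\Theta(|q|)$.

Divide the $B$ rounds into \emph{epochs} of $N$ rounds, and consider one epoch. For $t=1,\dots,N$, let $P_t(c)$ be $D'/\lambda$ times the number of calls to $c$ in round $t$, and let $Q_t=P_t-1$. At a moment between two sweeps of round $t$, let $S(c)\le P_t(c)$ be the same quantity for the calls made so far in this round. We write $\Delta$ for the change during one sweep.

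\begin{observation}\label{obs:P}
The functions $Q_t$ are independent and identically distributed. They satisfy $\E Q_t(c)=0$ and $\sum_cQ_t(c)=0$. Moreover $\frac13\le P_t\le2M$, and for each $c$ the sum of $|\nabla\Delta S(c)|$ over the sweeps of a round is at most $2M^2$.
\end{observation}
\noindent
The statements on $Q_t$ follow from~\eqref{eq:profile}. The lower bound on $P_t$ comes from the last shave. For the final statement, in each of the $M^2+1$ shaves at most $B$ sweeps call exactly one of two adjacent children, and each such sweep contributes $1/B$.

\medskip\noindent{\bf The flows.}
For each frequency $q\ne0$, split the epoch into \emph{blocks} of
\[
T_q=N\big/2^{\lceil\log_2\min(|q|,M)\rceil}
\]
consecutive rounds. Define $\bar Q_t$ by letting its coefficient at $q$ be the average of $\hat Q_{t'}(q)$ over the rounds $t'$ in the block of $t$. Let $\tau_q(t)=\dist(t,T_q\Z)/T_q$, a tent that vanishes at the ends of each block. Define $U_t$ and $A_t$, both with frequencies $1\le|q|\le M$ only, by
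\[
\hat U_t(q)=\gamma\,\tau_q(t)\,\widehat{\bar Q_t}(q),\qquad -\partial A_t=U_t ,
\]
and set $U_0=A_0=0$. Here $U_t$ is extra density, placed where the current block makes more calls than usual, and $A_t$ is the flow that produces it. In round $t$, every call to child $c$ will carry the flow
\[
J_t(c)=J+\frac{y_t(c)}{P_t(c)},\qquad\text{where } y_t=-J\bar Q_t+A_t-A_{t-1}.
\]
The term $-J\bar Q_t$ compensates for the fact that a child that is called more often would otherwise carry more than its share of $J$.

Let $\lambda F(c)$ be the total mass carried across $c$ since the start of the epoch. At a moment between sweeps of round $t$,
\begin{equation}\label{eq:F}
F=J(t-1)+JK_{t-1}+A_{t-1}+J_tS,\qquad\text{where } K_t=\sum_{t'\le t}(Q_{t'}-\bar Q_{t'}).
\end{equation}
Since $K_N=A_N=0$, the epoch ends with $F$ equal to the constant $JN$. Child $c$ will have density $u-\partial F(c)$. The next lemma is proved in Appendix~\ref{sec:app}.

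\begin{lemma}\label{lem:mom}
The flows satisfy the following.
\begin{enumerate}[(i)]
\item Always $|J_t|=O(\gamma M^4/N)$, $|\nabla J_t|=O(\gamma M^6/N)$ and $|\partial F|=O(\gamma M^4)$.
\item With probability at least $1-e^{-M}$, we have $|\partial F|\le\gamma$ at all children throughout the epoch.
\item Choose a child call of the epoch uniformly at random, say to $c$ in round $t$. Let $X=-\partial F(c)$ at the start of its sweep, and let $Y=J_t(c)-J$. Then
\[
\E X=\Omega(\gamma\alpha),\qquad \E X^2=O(\gamma^2\alpha),\qquad \E Y=0,\qquad \E Y^2=O(\gamma^2\alpha/N^2).
\]
\end{enumerate}
\end{lemma}

\noindent{\bf The plan.}
Call an epoch \emph{good} if the event in (ii) holds. Being offline, the adversary knows this in advance. In a bad epoch, it uses $(u,0)$-plans for all children, and then moves mass $JN\lambda$ from the left end of $I$ to the right end. The expected cost of these moves is at most $e^{-M}$ per unit of volume.

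Consider a good epoch. Let $\tilde F$ be the function on $I$ that is linear on each child and equals $\frac12(F(c)+F(c+1))$ at the boundary between $c$ and $c+1$. Between sweeps, we maintain that net mass $\lambda\tilde F(z)$ has crossed each interior point $z$ of $I$ during the epoch. Then child $c$ has uniform density $u-\partial F(c)>0$, and its reserve is intact. The flow through the two ends of $I$ is taken from, or added to, the masses $D_i$ placed there. These suffice: by (i), $F$ changes by at most $1$ in a round, and there are $B=D_i/\lambda$ rounds.

In a sweep, we serve the call to $c$ with a $(u-\partial F(c),J_t(c))$-plan. This carries $\lambda\Delta F(c)$ across each interior point of $c$. After the sweep we restore the invariant by sending $\lambda(\Delta\tilde F(z)-\Delta F(c))$ across each point $z$ of each child $c$. This costs at most $W'^2\sum_c|\nabla\Delta F(c)|$, where the sum is over all children of $I$.

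We have $\Delta F=J_t\Delta S$, and $|J_t|,|\nabla J_t|\le1$ by (i). By Observation~\ref{obs:P}, the sum of $|\nabla\Delta F(c)|$ over a round is at most $2M+2M^2\le4M^2$. So restoring the invariant costs at most $4M^2W'W_i$ per round. This is at most a $4M/B$ fraction of the round's volume $\lambda W_i$.

Altogether we have a $(u,J)$-plan. The parameters of each child call depend only on the random choices at level $i$, which are independent of the choices inside that call. Hence
\[
C_i(u,J)\le\E\,C_{i-1}(u+X,J+Y)+4M/B+e^{-M},
\]
where $(X,Y)$ is as in (iii) in a good epoch, and equals $(0,-J)$ in a bad one. By (i) and (ii), this modification changes the first two moments of $X/\gamma$ and $NY/\gamma$ by $O(M^8e^{-M})=o(\alpha)$. Setting $\xi=X/u$ proves Lemma~\ref{lem:level}.\qed

\section{Algorithm for Equally Spaced Points}\label{sec:alg}

In this section we prove Theorem~\ref{thm:ub}, which also gives the upper bound in Theorem~\ref{thm:tight}. The notation is independent of Section~\ref{sec:lb}.

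Let $s=k-h$. We view the points $1,\dots,n$ as half of the cycle $\Z_{2n}$, and maintain a fractional solution of mass $h+s/2$ on the cycle. Folding the cycle onto the path does not increase distances. Lemma~\ref{lem:round}(ii) then gives a deterministic algorithm, at the loss of a factor $2k/s\le2n/s$. So it suffices to achieve fractional ratio $O((n/s)^{3/2}\log n)$.

\subsection{Algorithm Description}

For $\theta:\Z_{2n}\to\R$, define
\[
\Lambda\theta(z)=\sum_{j\in\Z\setminus\{0\}}\frac{4}{\pi(4j^2-1)}\big(\theta(z)-\theta(z+j)\big),\qquad
\Gamma\theta(z)=\frac12\sum_{j=\pm1}\big(\theta(z+j)-\theta(z)\big)^2 .
\]
The matrix $\Lambda$ is symmetric and commutes with rotations. Its rows sum to zero, its diagonal entries are less than $2$, and its other entries are negative. The Fourier series of $2|\sin(t/2)|$ shows that $\Lambda$ is the positive semidefinite square root of the Laplacian of the cycle. Consequently
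\begin{equation}\label{eq:riesz}
\sum_z\Gamma\theta(z)=\sum_z(\Lambda\theta(z))^2,\qquad\text{and}\qquad
\sum_{z'}|\Lambda_{z'z}|\,\dist(z,z')=O(\log n)\ \text{ for all } z .
\end{equation}

Let $\mu=h+s/4$, $\bar u=\mu/(2n)$, $\kappa=16n/s$ and $S=\kappa\sqrt{32n/s}$. The state of the algorithm is a height function $\theta$, initially zero. It determines the server mass $x$ by
\[
u=\bar u+\frac{\Lambda\theta}{\kappa},\qquad
x=u+\frac{\Gamma\theta-(\Lambda\theta)^2+4\kappa^2}{S^2}.
\]
By~\eqref{eq:riesz}, the total mass of $x$ is $\mu+8n\kappa^2/S^2=h+s/2$, for every $\theta$.

Call $\theta$ \emph{admissible} if $u\ge0$ everywhere. Constants are admissible, and so is the minimum of two admissible functions. Hence every function has a least admissible majorant. Computing it is an obstacle problem, as in the divisible sandpile~\cite{LP09}.

\begin{center}
\fbox{\parbox{0.85\textwidth}{
{\bf Serving a request at $r$.} While $x(r)<1$, perform the following \emph{step}:
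\begin{enumerate}
\item Increase $\theta(r)$ by $1$.
\item Replace $\theta$ by its least admissible majorant.
\end{enumerate}}}
\end{center}

The intuition is as follows. Raising $\theta(r)$ draws mass to $r$ from every distance scale at about the same cost, which accounts for the factor $\log n$. Every step also raises $\theta$ under a server of the adversary. As long as $\theta$ is Lipschitz, the adversary can undo this only by moving. The term $u$ alone would allow slopes of order $\kappa\log n$, and we would lose a second logarithm. The other term of $x$ prevents this. It keeps a full server wherever $\theta$ is steep, so that no step starts there.

\subsection{Analysis}

\begin{lemma}\label{lem:inv}
After every step, $0\le u\le1+2/\kappa$, the function $\theta$ is $2S$-Lipschitz, and $x\ge u+\Gamma\theta/S^2$. Moreover, $u=0$ wherever the second part of the step raised $\theta$.
\end{lemma}
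\begin{proof}
The three invariants hold initially. Let $\theta^\circ$ be the function after the first part of a step, and $\theta'$ its least admissible majorant.

Since $x(r)<1$, we had $u(r)<1$ and $\Gamma\theta(r)<S^2$. So the two slopes at $r$ were less than $\sqrt2S$ in absolute value, and $\theta^\circ$ is $2S$-Lipschitz. It follows that $\theta'(\cdot\pm1)+2S$ are admissible majorants of $\theta^\circ$. By minimality they are at least $\theta'$, so $\theta'$ is $2S$-Lipschitz.

If $\theta'(z)>\theta^\circ(z)$, then the new value of $u(z)$ is $0$. Otherwise we could lower $\theta'(z)$ slightly, which only increases $u$ elsewhere. If $\theta'(z)=\theta^\circ(z)$, then $\Lambda\theta'(z)\le\Lambda\theta^\circ(z)$. The first part of the step increases $u$ only at $r$, and by less than $2/\kappa$. Thus $u\le1+2/\kappa$. This gives $|\Lambda\theta'|\le2\kappa$, and hence the bound on $x$.
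\end{proof}

In particular, $x$ is nonnegative. We next bound the total height.

\begin{lemma}\label{lem:height}
At all times, $\sum_z\theta(z)\le\frac{64nS}{s}\,(\OPT_h+hn)$. In particular, each request causes finitely many steps.
\end{lemma}
\begin{proof}
Let $T$ be the number of steps so far. Consider a step from $\theta$ to $\theta'=\theta+\delta$, and let $u'$ be the new value of $u$. Since $\Lambda$ is positive semidefinite,
\[
\tfrac12\langle\theta',\Lambda\theta'\rangle-\tfrac12\langle\theta,\Lambda\theta\rangle\le\langle\Lambda\theta',\delta\rangle=\kappa\Big(\langle u',\delta\rangle-\bar u\sum_z\delta(z)\Big).
\]
By Lemma~\ref{lem:inv}, $\langle u',\delta\rangle=u'(r)\le1+2/\kappa$. Summing over the steps and using $\langle\theta,\Lambda\theta\rangle\ge0$ gives
\begin{equation}\label{eq:avg}
\frac1{2n}\sum_z\theta(z)\le\frac{(1+2/\kappa)\,T}{\mu}.
\end{equation}

Now let $Y$ be the adversary's configuration, and let the adversary serve each request first. Each step increases $\theta(Y)$ by at least $1$. A move of length $\ell$ by the adversary decreases $\theta(Y)$ by at most $2S\ell$. The maximum of $\theta$ exceeds its average by at most $2Sn$. Therefore
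\[
T\le h\max_z\theta(z)+2S\cdot\OPT_h\le\frac{h(1+2/\kappa)}{\mu}\,T+2S(\OPT_h+hn).
\]
As $h(1+2/\kappa)\le\mu-s/8$, we get $T\le(16\mu S/s)(\OPT_h+hn)$. Substituting this in~\eqref{eq:avg} proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ub}]
Consider a step from $\theta$ to $\theta+\delta$, where $\delta\ge0$. Since $x$ is a quadratic function of $\theta$, it changes by $\sum_z\delta(z)v_z$, where $v_z$ is the derivative of $x$ with respect to $\theta(z)$ at the midpoint $\theta+\delta/2$. The midpoint is $2S$-Lipschitz and satisfies $|\Lambda(\theta+\delta/2)|\le2\kappa$. So for $z'\ne z$,
\[
|v_z(z')|\le|\Lambda_{z'z}|\Big(\frac1\kappa+\frac{4\kappa}{S^2}\Big)+\frac2S\cdot\mathbf 1[\dist(z,z')=1].
\]
The entries of $v_z$ sum to zero, because the total mass is constant. We can therefore realize $v_z$ by routing all mass through $z$. By~\eqref{eq:riesz} and $S\ge\kappa$, this costs $O(\log n/\kappa)$.

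Hence the total fractional cost is $O(\log n/\kappa)\sum_z\theta(z)$. By Lemma~\ref{lem:height}, this is
\[
O\big((n/s)^{3/2}\log n\big)\cdot(\OPT_h+hn),
\]
as required.
\end{proof}

\section{Concluding Remarks}

We close with the questions that we consider most interesting.

\begin{itemize}
\item Is the ratio on the whole line $O(\log h)$ when $k=2h$? Our algorithm uses translation invariance to keep $\theta$ Lipschitz, and its cost analysis needs the servers to be dense. A general algorithm would have to adapt the operator $\Lambda$ to the positions of the servers.
\item Is any metric harder than the line when $k\ge2h$? For randomized algorithms, the worst case is now between $\Omega(\log h)$ and $O(\log^2h)$.
\item What happens with few extra servers? In particular, is the deterministic ratio on the line $O(k/(k-h+1)+\log h)$ for all $k\ge h$?
\end{itemize}

\begin{thebibliography}{99}

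\bibitem{BEJK19} N.~Bansal, M.~Eli\'a\v{s}, {\L}.~Je\.z, and G.~Koumoutsos. The $(h,k)$-server problem on bounded depth trees. \emph{ACM Trans. Algorithms}, 15(2), 2019. arXiv:1608.08527.

\bibitem{BEJKP18} N.~Bansal, M.~Eli\'a\v{s}, {\L}.~Je\.z, G.~Koumoutsos, and K.~Pruhs. Tight bounds for Double Coverage against weak adversaries. \emph{Theory Comput. Syst.}, 62(2), 2018.

\bibitem{BBCJ20} M.~Bienkowski, J.~Byrka, C.~Coester, and {\L}.~Je\.z. Unbounded lower bound for $k$-server against weak adversaries. In \emph{STOC}, 2020. arXiv:1911.01592.

\bibitem{BCR23} S.~Bubeck, C.~Coester, and Y.~Rabani. The randomized $k$-server conjecture is false! In \emph{STOC}, 2023. arXiv:2211.05753.

\bibitem{BCLLM18} S.~Bubeck, M.~B. Cohen, Y.~T. Lee, J.~R. Lee, and A.~M\k{a}dry. $k$-server via multiscale entropic regularization. In \emph{STOC}, 2018.

\bibitem{BGMN19} N.~Buchbinder, A.~Gupta, M.~Molinaro, and J.~Naor. $k$-servers with a smile: Online algorithms via projections. In \emph{SODA}, 2019.

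\bibitem{CKL21} C.~Coester, E.~Koutsoupias, and P.~Lazos. The infinite server problem. \emph{ACM Trans. Algorithms}, 17(3), 2021. arXiv:1702.08474.

\bibitem{CKZ26} C.~Coester, E.~Koutsoupias, and M.~Zbysi\'nski. The $k$-server conjecture is true. arXiv:2609.15979, 2026.

\bibitem{Kou99} E.~Koutsoupias. Weak adversaries for the $k$-server problem. In \emph{FOCS}, 1999.

\bibitem{KP95} E.~Koutsoupias and C.~H. Papadimitriou. On the $k$-server conjecture. \emph{J. ACM}, 42(5), 1995.

\bibitem{LP09} L.~Levine and Y.~Peres. Strong spherical asymptotics for rotor-router aggregation and the divisible sandpile. \emph{Potential Anal.}, 30, 2009.

\bibitem{MMS90} M.~S. Manasse, L.~A. McGeoch, and D.~D. Sleator. Competitive algorithms for server problems. \emph{J. Algorithms}, 11(2), 1990.

\bibitem{OAI26} OpenAI. Squared-logarithmic randomized $k$-server on arbitrary metrics. Preprint, \texttt{github.com/openai/math}, September 2026.

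\bibitem{ST85} D.~D. Sleator and R.~E. Tarjan. Amortized efficiency of list update and paging rules. \emph{Commun. ACM}, 28(2), 1985.

\bibitem{Tur05} D.~T\"urko\u{g}lu. The $k$-server problem and fractional analysis. Master's thesis, University of Chicago, 2005.

\bibitem{Young94} N.~E. Young. The $k$-server dual and loose competitiveness for paging. \emph{Algorithmica}, 11(6), 1994.

\end{thebibliography}

\appendix

\section{Proof of Lemma~\ref{lem:mom}}\label{sec:app}

We use the notation of Section~\ref{sec:level}. We first compute the spectrum of one round. For $q\ne0$, let $v_q=\E|\hat Q_t(q)|^2$.

\begin{lemma}\label{lem:spec}
Always $|\hat Q_t(q)|=O(M^2/q^2)$. Moreover $v_q=O(\min(q^{-2},M^2q^{-4}))$, and $v_q=\Omega(q^{-2})$ for $|q|\le M/4$.
\end{lemma}
\begin{proof}
Let $g(c)$ be the value of $G_0/\lambda$ at the midpoint of child $c$. Replacing $G_0$ by $G_x$ multiplies $\hat g(q)$ by $\omega^x$, where $\omega=e^{-2\pi\mathrm{i}q/M}$. If $M$ divides $q$, then $\hat g(q)=0$, because the average of the $G_x$ is constant. In this case $\hat Q_t(q)=0$.

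Suppose that $M$ does not divide $q$. The slope of $G_0$ increases by $2/M$ at every multiple of $w$, and in addition drops by $2$ at the peak. So the second difference of $g$ is a function of period $B=\nu/M$, minus $W'/\lambda$ at each of the two children next to the peak. The periodic part has no coefficient at $q$. Thus
\[
4\sin^2(\pi q/\nu)\,|\hat g(q)|=\frac{2W'}{\nu\lambda}\,|\cos(\pi q/\nu)| .
\]
Hence $|\hat g(q)|=O(q^{-2})$, and $|\hat g(q)|=\Omega(q^{-2})$ for $|q|\le\nu/4$. Let $\varrho=1-p(1-\cos(2\pi q/M))$. By~\eqref{eq:profile},
\[
\hat Q_t(q)=\hat g(q)\Big(\omega^{x_0}+\sum_{j<M^2}(\omega^{x_{j+1}}-\varrho\,\omega^{x_j})\Big).
\]
This gives the first bound. The terms in the bracket are martingale differences, so
\[
v_q=|\hat g(q)|^2\big(1+M^2(1-\varrho^2)\big).
\]
Finally, $1-\varrho^2=O(\min(1,q^2/M^2))$, and $1-\varrho^2=\Omega(q^2/M^2)$ for $|q|\le M/4$.
\end{proof}

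\begin{proof}[Proof of Lemma~\ref{lem:mom}]
Recall that $|J|\le\gamma/N$, $N\ge M^{20}$ and $T_q=\Theta(N/\min(|q|,M))$. Lemma~\ref{lem:spec} gives
\begin{equation}\label{eq:sums}
\sum_q\frac{v_q}{T_q}=O(\alpha),\qquad
\sum_{|q|\le M}\frac{v_q}{T_q}=\Omega(\alpha),\qquad
\sum_qq^2v_qT_q=O(Nm),\qquad
\sum_qq^2v_q=O(M).
\end{equation}
The coefficient of $\bar Q_t$ at $q$ has second moment $v_q/T_q$. The tent $\tau_q$ changes by $1/T_q$ per round, and $\tau_q(t-1)=0$ unless rounds $t-1$ and $t$ lie in the same block. Hence the coefficient of $A_t-A_{t-1}$ at $q$ is that of $\bar Q_t$ times a fixed number of modulus $O(\gamma/(|q|T_q))=O(\gamma/N)$. As $|J|\le\gamma/N$, the same is true of $y_t$. By Parseval's identity and~\eqref{eq:sums},
\begin{equation}\label{eq:y}
\E\|y_t\|^2=O(\gamma^2\alpha/N^2),\qquad \E\|\nabla y_t\|^2=O(\gamma^2M^2/N^3).
\end{equation}

\medskip\noindent{\bf Part (i).}
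Suppose that a function has mean zero and coefficients $O(M^2/q^2)$. Then it and its derivative $\nabla$ are bounded by $O(M^2\log\nu)=O(M^3)$. Hence $|y_t|,|\nabla y_t|=O(\gamma M^3/N)$. By Observation~\ref{obs:P}, $P_t\ge\frac13$ and $|\nabla P_t|,|\nabla S|\le2M^2$. The bounds on $J_t$ and $\nabla J_t$ follow.

By~\eqref{eq:F}, at a moment in round $t$ we have
\begin{equation}\label{eq:X}
-\partial F=Z_t-J\,\partial S-\partial(y_tS/P_t),\qquad\text{where } Z_t=U_{t-1}-J\,\partial K_{t-1}.
\end{equation}
The last two terms are $O(\gamma M^6/N)$ in absolute value, since $0\le S/P_t\le1$ and $|\nabla(S/P_t)|=O(M^2)$.

Write $Z_t=\sum_{t'=1}^NZ_{t,t'}$, where $Z_{t,t'}$ is linear in $Q_{t'}$. The number $\hat Q_{t'}(q)$ enters $\hat U_{t-1}(q)$ with weight at most $\gamma M/N$, and it enters $\hat K_{t-1}(q)$ with weight in $[-1,1]$. So the $Z_{t,t'}$ are independent, have mean zero, and satisfy $|Z_{t,t'}|=O(\gamma M^4/N)$. This gives the bound on $\partial F$.

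\medskip\noindent{\bf Part (ii).}
By Hoeffding's inequality, $\Pr[|Z_t(c)|>\gamma/2]\le2\exp(-\Omega(N/M^8))$. There are only $N\nu=M^{O(1)}$ pairs $(t,c)$. A union bound and~\eqref{eq:X} give the claim.

\medskip\noindent{\bf Part (iii).}
Given the random choices of the epoch, the random call lies in a uniformly random round $t$, and it is to child $c$ with probability $P_t(c)/\nu$. Since $Y=y_t(c)/P_t(c)$ and $\sum_cy_t(c)=0$, we get $\E Y=0$. Since $P_t\ge\frac13$, we also get $\E Y^2\le3\max_t\E\|y_t\|^2$, which is bounded in~\eqref{eq:y}.

For $\E X$, we split~\eqref{eq:X} into three parts.
\begin{enumerate}
\item \emph{The term $U_{t-1}$.} As $U_{t-1}$ has mean zero over $c$, its expectation at the random call is
\[
\frac1N\sum_{t=1}^N\E\sum_q\overline{\hat Q_t(q)}\,\hat U_{t-1}(q)
=\gamma\sum_{1\le|q|\le M}\frac{v_q}{T_q}\cdot\frac1N\sum_{t=1}^N\tau_q(t-1).
\]
The average of $\tau_q$ is $\frac14$, so this is $\Omega(\gamma\alpha)$ by~\eqref{eq:sums}.
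\item \emph{The term $-J\partial(K_{t-1}+S)$.} Negating all positions $x_j$ of the walks preserves their distribution. It replaces the set of children called in each sweep by its mirror image, and it does the same to $K_{t-1}$ and $S$. The centered derivative $\partial$ changes sign under reflection, so this term has expectation $0$.
\item \emph{The term $-\partial(y_tS/P_t)$.} We have $|\nabla(y_tS/P_t)|\le|\nabla y_t|+O(M^2)|y_t|$ and $P_t\le2M$. By~\eqref{eq:y}, the second moment of this term is $O(\gamma^2M^6/N^3)$. So its expectation is $O(\gamma M^3/N^{3/2})=o(\gamma\alpha)$ in absolute value.
\end{enumerate}
Therefore $\E X=\Omega(\gamma\alpha)$.

It remains to bound $\E X^2$. The last two terms of~\eqref{eq:X}, and the summand $Z_{t,t}$, are each $O(\gamma M^6/N)$. They contribute $O(\gamma^2M^{12}/N^2)=O(\gamma^2\alpha)$. The rest, $Z_t-Z_{t,t}$, is independent of $P_t$, and $\E P_t(c)=1$. So its second moment at a random call of round $t$ is
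\[
\E\|Z_t-Z_{t,t}\|^2\le\E\|Z_t\|^2\le2\,\E\|U_{t-1}\|^2+2J^2\,\E\|\partial K_{t-1}\|^2 .
\]
The first term on the right is $O(\gamma^2\alpha)$ by~\eqref{eq:sums}. For the second, completed blocks contribute nothing to $\hat K_{t-1}(q)$, so $\E|\hat K_{t-1}(q)|^2\le T_qv_q$. By~\eqref{eq:sums}, the second term is $O(J^2Nm)=O(\gamma^2\alpha)$.
\end{proof}

\end{document}
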